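\documentclass[12pt]{amsart}
\usepackage{amssymb}
\calclayout
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\liek}{\mathfrak k}
\newcommand{\liep}{\mathfrak p}
\newcommand{\lieu}{\mathfrak u}
\newcommand{\muip}{\mu_{i\liep}}
\newcommand{\slope}{\widehat\mu}
\newcommand{\smax}{\widehat\mu_{\max}}
\newcommand{\adeg}{\operatorname{\widehat{deg}}}
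\newcommand{\rk}{\operatorname{rk}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\eps}{\varepsilon}

\title[Tensor products of semistable lattices]{Gradient maps and tensor products of semistable lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Bost's conjecture that the tensor product of two semistable
Hermitian bundles over the ring of integers of a number field is
semistable. The proof combines the gradient map of a real reductive
group with an estimate for the covolume of lattices of invariant
tensors. We also obtain sharp lower bounds for heights of semistable
subspaces and for norms on orbits of integral tensors.
\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be a number field with ring of integers $\OO$, and let $E$ be a
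nonzero Hermitian bundle over $\OO$, that is, a finitely generated
projective $\OO$-module with a Hermitian norm at every infinite place.
It has an Arakelov degree $\adeg E$ and a slope
$\slope(E)=\adeg E/\rk E$. Let $\smax(E)$ be the largest slope of a
nonzero submodule of $E$. One calls $E$ \emph{semistable} if
$\smax(E)=\slope(E)$. For $\K=\Q$ a Hermitian bundle is a Euclidean
lattice, and its degree is minus the logarithm of its covolume.

In 1997 Bost conjectured that semistability is preserved by tensor
products (see \cite{BostChen}). We prove the conjecture for all ranks
and all number fields.

\begin{theorem}\label{intro main}
Let $E$ and $F$ be nonzero Hermitian bundles over $\OO$.
\begin{enumerate}
\item (Theorem~\ref{main}) If $E$ and $F$ are semistable, then so is
$E\otimes F$.
\item (Corollary~\ref{HN}) The Harder--Narasimhan filtration of
$E\otimes F$ is the tensor product of those of $E$ and $F$. In
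particular,
\[
\smax(E\otimes F)=\smax(E)+\smax(F).
\]
\item (Corollary~\ref{lattices}) Let $\K=\Q$. If every sublattice of $E$
and of $F$ has covolume at least $1$, then the same holds for
$E\otimes F$.
\end{enumerate}
\end{theorem}

For vector bundles on a compact Riemann surface the analogue of (1)
follows from the theorem of Narasimhan and Seshadri \cite{NS}. Ramanan
and Ramanathan \cite{RR} gave a proof by geometric invariant theory. In
the arithmetic case the inequality $\ge$ in (2) is obvious, and the
opposite inequality has been known up to an error term. Chen \cite{Chen}
adapted the method of \cite{RR} and obtained the error
$\log\rk E+\log\rk F$. This was reduced by Andr\'e \cite{Andre}, by
Gaudron and R\'emond \cite{GR} and by Bost and Chen \cite{BostChen}. The
best general result known to us is that of \cite{BostChen}, where the
error is $\frac12\sum_{j=2}^{n}1/j$ with $n=\min(\rk E,\rk F)$, and
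where the conjecture is proved for $\rk E\cdot\rk F\le 9$. The
conjecture is also known for bundles with a multiplicity free group of
automorphisms, by work of Coulangeon and Nebe \cite{CN} and of R\'emond
\cite{Remond}.

On the way to Theorem~\ref{intro main} we establish an inequality for
bundles $E_1,\dots,E_d$ which need not be semistable. Call a submodule
$V$ of rank $r$ of $W=\bigotimes_iE_i^{\otimes a_i}$ \emph{geometrically
semistable} if the line $\det V\subset\bigwedge^rW$ is not in the null
cone of $\prod_i\SL(E_i)$ (Definition~\ref{geom ss}).

\begin{theorem}\label{intro second}
\begin{enumerate}
\item (Theorem~\ref{height}) If $V\subset\bigotimes_iE_i^{\otimes a_i}$
is geometrically semistable, then $\slope(V)\le\sum_ia_i\slope(E_i)$.
\item (Theorem~\ref{capacity}) Let
$T\in\Z^{n_1}\otimes\dots\otimes\Z^{n_d}$, $d\ge2$, and let
$G=\prod_i\SL(n_i,\R)$. If $0\notin\overline{G\cdot T}$, then
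$\|g\cdot T\|^2\ge\max_in_i$ for all $g\in G$.
\end{enumerate}
\end{theorem}

Both bounds are attained. Part (1) is a lower bound for the height of a
semistable point. Bounds of this kind, with error terms depending on the
ranks, are due to Bost \cite{BostCycles}, Zhang \cite{Zhang}, Chen
\cite{Chen} and Maculan \cite{Maculan}, among others. A lower bound as in
(2), but one which tends to $0$ as the $n_i$ grow, is used in the
analysis of tensor scaling algorithms \cite{BGOWW}.

Our proof of Theorem~\ref{intro main} starts from the point of view of
Heinzner and Schwarz \cite{HS}. They study the orbits of a real reductive
group $G=K\exp\liep$ by means of the $\liep$-component of the moment map,
now called the gradient map. For us $G$ is the product of the special
linear groups of $E$ and $F$ at one infinite place, and $\exp\liep$ is a
space of metrics on $E$ and $F$. Let $V\subset E\otimes F$. The gradient
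map at $\det V$ measures how $\slope(V)$ changes with the metrics. If the
orbit closure of $\det V$ meets the zero fiber outside the origin, then
Theorem~\ref{intro second}(1) applies. Otherwise the Hilbert--Mumford
criterion gives a ray in $\exp\liep$ along which $\slope(V)$ increases.
This ray need not be algebraic or defined over $\K$. We follow it until
$E$ or $F$ ceases to be stable, and then use induction on the rank.
Reduction to the boundary of the set of semistable lattices was used for
other problems by Shapira and Weiss \cite{SW} and by Regev and
Stephens-Davidowitz \cite{RSD}.

The new ingredient is in the proof of Theorem~\ref{intro second}(1). The
usual argument evaluates one integral invariant at $\det V$. The
invariants of $\SL(n)$ in $(\Z^n)^{\otimes N}$ are spanned by products of
determinants, whose length is exponential in $N$, and this produces the
error terms. We use the lattice $\Lambda_{n,N}$ generated by these
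products as a whole. It is semistable, because the symmetric group acts
irreducibly on it, and its slope is $o(N)$ (Theorem~\ref{small slope}).
So the error disappears as $N\to\infty$.

\section{Hermitian bundles and slopes}\label{slopes}

We recall the formalism of Stuhler \cite{Stuhler} and Grayson
\cite{Grayson}; see also \cite[Appendix A]{BostBourbaki} and
\cite{BostChen}. A \emph{Hermitian bundle} is a finitely generated
projective $\OO$-module $E$ with a Hermitian norm $\|\ \|_\sigma$ on
$E_\sigma:=E\otimes_\sigma\C$ for each embedding
$\sigma\colon\K\to\C$, the family being invariant under complex
conjugation. Submodules, torsion free quotients and duals inherit norms.
Tensor products and exterior powers are normed so that the bases obtained
from orthonormal bases are orthonormal. A \emph{subbundle} is a submodule
with torsion free quotient. For a nonzero $x\in\det E$ one sets
\[
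\adeg E=\frac1{[\K:\Q]}\Bigl(\log\#(\det E/\OO x)
-\sum_\sigma\log\|x\|_\sigma\Bigr).
\]
This does not depend on $x$. We say that $E$ is \emph{stable} if
$\slope(E')<\slope(E)$ for every subbundle $0\ne E'\ne E$. An
$\OO$-linear map has \emph{norm at most $C$} if its operator norm is at
most $C$ at every $\sigma$. We use the following standard facts.

\begin{itemize}
\item[(S1)] If $E'\subset E$ is a subbundle, then
$\adeg E=\adeg E'+\adeg E/E'$. Moreover $\slope(E^\vee)=-\slope(E)$ and
$\slope(E\otimes F)=\slope(E)+\slope(F)$. If $\Lambda$ is a Euclidean
lattice, then $\adeg(\Lambda\otimes_\Z\OO)=-\log\covol\Lambda$.
\item[(S2)] If there is an injective map $E\to F$ of norm at most $C$,
then $\smax(E)\le\smax(F)+\log C$.
\item[(S3)] For each $c\in\R$ only finitely many subbundles of $E$ have
slope at least $c$. There is a unique largest submodule of slope
$\smax(E)$, and it is a subbundle.
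\item[(S4)] There is a unique chain of subbundles
$0=E_0\subset\dots\subset E_l=E$ whose successive quotients are
semistable of strictly decreasing slopes. This is the
\emph{Harder--Narasimhan filtration}, and $\slope(E_1)=\smax(E)$.
\end{itemize}

By (S1), $E$ is semistable if and only if all its nonzero torsion free
quotients have slope at least $\slope(E)$. Hence the dual of a semistable
bundle is semistable.

\begin{lemma}\label{extension}
Let $0\ne E'\ne E$ be a subbundle. Then
$\smax(E)\le\max\{\smax(E'),\smax(E/E')\}$.
\end{lemma}

\begin{proof}
Let $V\subset E$. The map $V/(V\cap E')\to E/E'$ is injective of norm at
most $1$. Now apply (S1) to $V\cap E'\subset V$ and use (S2).
\end{proof}

In particular, $\smax(\OO^n)=0$ for the standard norms.

\begin{lemma}\label{slope inequality}
Let $A$ and $B$ be semistable. If there is a nonzero map
$\varphi\colon A\to B$ of norm at most $1$, then
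$\slope(A)\le\slope(B)$.
\end{lemma}

\begin{proof}
We have $\slope(A)\le\slope(A/\ker\varphi)\le\smax(B)=\slope(B)$.
\end{proof}

The next observation is due to Bost \cite{BostBourbaki}.

\begin{lemma}\label{irreducible}
Let $\Lambda$ be a Euclidean lattice with a group of isometries $\Gamma$
which acts irreducibly on $\Lambda\otimes\C$. Let $L$ be a Hermitian
bundle of rank one over $\OO$. Then $\Lambda\otimes_\Z L$ is semistable.
\end{lemma}

\begin{proof}
The subbundle given by (S3) is nonzero and $\Gamma$-stable. Since
$\Gamma$ acts irreducibly on $\Lambda\otimes\K$, this subbundle is all of
$\Lambda\otimes_\Z L$.
\end{proof}

\section{The gradient map}\label{gradient}

Let $\D$ be $\R$ or $\C$, and fix positive integers $n_1,\dots,n_d$,
$a_1,\dots,a_d$ and $r$. Set
\[
U=\prod_i\SU(n_i),\qquad U^\C=\prod_i\SL(n_i,\C),\qquad
G=\prod_i\SL(n_i,\D).
\]
Then $G=K\exp\liep$, where $K=G\cap U$ and $\liep\subset i\lieu$ consists
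of the tuples of self-adjoint matrices over $\D$ of trace zero. Thus $G$
is a compatible subgroup of $U^\C$ in the sense of \cite{HS}. Consider
the representation
\[
Z=\bigwedge\nolimits^r\Bigl(\bigotimes_i(\C^{n_i})^{\otimes a_i}\Bigr)
\]
of $U^\C$, and let $Z_\D$ be its set of $\D$-points. The function
$\rho(z)=\|z\|^2$ defines a moment map $\mu\colon Z\to\lieu^*$ by
\[
\mu(z)(\xi)=\frac d{dt}\Big|_{t=0}\rho(\exp(it\xi)\cdot z)
=2\operatorname{Re}\langle i\xi\cdot z,z\rangle .
\]
The \emph{gradient map} $\muip\colon Z\to(i\liep)^*$ is obtained by
restricting $\mu(z)$ to $i\liep$. It vanishes at $z$ exactly when $z$ is
a critical point of $\rho$ on $G\cdot z$.

We need two results, which are special cases of Theorem~1.1 and \S15 of
\cite{HS}. For linear actions they go back to Kempf and Ness \cite{KN},
Birkes \cite{Birkes} and Richardson and Slodowy \cite{RS}.

\begin{itemize}
\item[(G1)] If $\mu(z)=0$, then $U^\C\cdot z$ is closed.
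\item[(G2)] If $0\in\overline{G\cdot z}$, then there is a $\xi\in\liep$
such that $\exp(t\xi)\cdot z\to0$ as $t\to+\infty$.
\end{itemize}

\begin{proposition}\label{alternative}
Let $0\ne z\in Z_\D$.
\begin{enumerate}
\item If $0\notin\overline{G\cdot z}$, then $P(z)\ne0$ for some
homogeneous $U^\C$-invariant polynomial $P$ on $Z$ of positive degree.
\item If $0\in\overline{G\cdot z}$, then there is a $\xi\in\liep$ such
that $t\mapsto\|\exp(t\xi)\cdot z\|$ is strictly decreasing and tends to
$0$ as $t\to+\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (1), $\rho$ attains its minimum on $\overline{G\cdot z}$ at a
point $z_0\ne0$ of $Z_\D$, and $\muip(z_0)=0$. If $\D=\C$, then
$i\liep=\lieu$. If $\D=\R$, then $\lieu=\liek\oplus i\liep$, and
$\langle\xi\cdot z_0,z_0\rangle=0$ for $\xi\in\liek$, since $z_0$ is real
and $\xi$ acts by a real skew-symmetric matrix. In both cases
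$\mu(z_0)=0$, so $U^\C\cdot z_0$ is closed by (G1). Invariant polynomials
separate this orbit from $\{0\}$. Hence some homogeneous invariant $P$ of
positive degree satisfies $P(z)=P(z_0)\ne0$.

In case (2), take $\xi$ as in (G2). It acts on $Z$ as a self-adjoint
operator, so $z$ is an orthogonal sum of eigenvectors of $\xi$. The
eigenvalues which occur must all be negative.
\end{proof}

\section{Lattices of highest weight vectors}\label{highest}

Fix $n\ge1$. We give $(\R^n)^{\otimes N}$ its standard inner product, for
which the symmetric group $\Sym_N$ acts by isometries. Let
$e_1,\dots,e_n$ be the standard basis of $\R^n$ and $\eps_1,\dots,\eps_n$
the corresponding weights. Let $X_{ab}$ denote the Lie algebra action on
tensors of the matrix unit which sends $e_b$ to $e_a$. Its adjoint is
$X_{ba}$. For $\lambda\in\Z^n$ with $\sum\lambda_a=N$ set
\[
H^\lambda=\{v\in(\R^n)^{\otimes N};\ X_{aa}v=\lambda_av\text{ for all }a,
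\ X_{ab}v=0\text{ for }a<b\}.
\]
By Schur--Weyl duality, $H^\lambda=0$ unless $\lambda$ is a partition,
i.e., $\lambda_1\ge\dots\ge\lambda_n\ge0$, and in that case
$H^\lambda\otimes\C$ is an irreducible $\Sym_N$-module. Set
$f^\lambda=\dim H^\lambda$.

For $1\le c\le n$ let
\[
\delta_c=\sum_{\pi\in\Sym_c}\sgn(\pi)\,
e_{\pi(1)}\otimes\dots\otimes e_{\pi(c)},
\]
and let $\delta_0=1$. If $\lambda$ is a partition with columns of lengths
$c_1,\dots,c_l$, then $\delta_{c_1}\otimes\dots\otimes\delta_{c_l}$ is a
nonzero element of $H^\lambda$. Let $S^\lambda$ be the $\Z$-span of its
$\Sym_N$-orbit. This is the Specht lattice. It lies in
$(\Z^n)^{\otimes N}$ and, by irreducibility, it spans $H^\lambda$. Set
\[
D(\lambda)=2\log\covol S^\lambda,\qquad
\gamma_i(\lambda)=\prod_{j<i}
\Bigl(1+\frac1{\lambda_j-\lambda_i+i-j}\Bigr).
\]

The Gram determinant of $S^\lambda$ was computed by James and Murphy
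\cite{JM}. We need only an upper bound, and we include a proof.

\begin{proposition}\label{branching}
Let $\lambda$ be a partition of $N\ge1$. Then
\[
f^\lambda=\sum_if^{\lambda-\eps_i}\quad\text{and}\quad
D(\lambda)\le\sum_i\bigl(D(\lambda-\eps_i)
+f^{\lambda-\eps_i}\log\gamma_i(\lambda)\bigr),
\]
where $i$ runs over the indices for which $\lambda-\eps_i$ is a
partition.
\end{proposition}

\begin{proof}
Write $v\in H^\lambda$ as $\sum_jv_j\otimes e_j$, where
$v_j\in(\R^n)^{\otimes(N-1)}$ has weight $\lambda-\eps_j$. The equations
$X_{ab}v=0$ say that
\begin{equation}\label{raising}
X_{ab}v_a=-v_b,\qquad X_{ab}v_j=0\ \text{ for }j\ne a\qquad(a<b).
\end{equation}
Let $H_i=\{v\in H^\lambda;\ v_j=0\text{ for }j>i\}$. These subspaces are
rational, and $0=H_0\subset\dots\subset H_n=H^\lambda$. By
\eqref{raising}, $v\mapsto v_i$ is a map
$p_i\colon H_i\to H^{\lambda-\eps_i}$. It is $\Sym_{N-1}$-equivariant and
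has kernel $H_{i-1}$. In particular, $H_i=H_{i-1}$ if $\lambda-\eps_i$ is
not a partition.

Suppose that $\lambda-\eps_i$ is a partition. Then $\lambda$ has a column
of length $i$. Let $\delta'$ be the tensor product of the $\delta_c$ over
the other columns. Then $\delta'\otimes\delta_i\in S^\lambda\cap H_i$ and
$p_i(\delta'\otimes\delta_i)=\delta'\otimes\delta_{i-1}$. By
equivariance,
\begin{equation}\label{onto}
p_i(S^\lambda\cap H_i)\supset S^{\lambda-\eps_i}.
\end{equation}
Thus $H_i/H_{i-1}\simeq H^{\lambda-\eps_i}$, which gives the formula for
$f^\lambda$.

We now compare the norms on these two spaces. The Casimir operator
$\Omega=\sum_{a,b}X_{ab}X_{ba}$ is self-adjoint and commutes with every
$X_{ab}$. If $u$ has weight $\nu$, then
\begin{equation}\label{casimir}
\Omega u=c(\nu)u+2\sum_{a<b}X_{ba}X_{ab}u,\qquad
c(\nu)=\sum_a\nu_a(\nu_a+n+1-2a).
\end{equation}
Let $v\in H_i$. Let $v_j'$ be the orthogonal projection of $v_j$ to the
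eigenspace of $\Omega$ with eigenvalue $c(\lambda-\eps_i)$, and set
$v'=\sum_jv_j'\otimes e_j$. The projection commutes with the $X_{ab}$, so
$v'\in H_i$. By \eqref{casimir} we have $v_i'=v_i$, so $v'-v\in H_{i-1}$.
Let $j<i$. Then
$c(\lambda-\eps_i)-c(\lambda-\eps_j)=2(\lambda_j-\lambda_i+i-j)$. Take
$u=v_j'$ in \eqref{casimir}, form the inner product with $v_j'$ and use
\eqref{raising}. We obtain
\[
(\lambda_j-\lambda_i+i-j)\,\|v_j'\|^2=\sum_{b>j}\|v_b'\|^2 .
\]
Descending induction on $j$ gives
$\|v'\|^2=\gamma_i(\lambda)\|v_i\|^2$. Hence the quotient norm of $v$ in
$H_i/H_{i-1}$ is at most $\gamma_i(\lambda)^{1/2}\|p_i(v)\|$.

Let $Q_i$ be the image of $S^\lambda\cap H_i$ in $H_i/H_{i-1}$. The last
estimate and \eqref{onto} show that
\[
2\log\covol Q_i\le D(\lambda-\eps_i)
+f^{\lambda-\eps_i}\log\gamma_i(\lambda).
\]
Since $\covol S^\lambda=\prod_i\covol Q_i$, the proposition follows.
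\end{proof}

For a word $w=w_1\cdots w_N$ in the letters $1,\dots,n$ set
$\nu^w(t)=\eps_{w_1}+\dots+\eps_{w_t}$, $0\le t\le N$. We call $w$ a
\emph{ballot sequence} if every $\nu^w(t)$ is a partition. Let
$\mathcal B_\lambda$ be the set of ballot sequences with
$\nu^w(N)=\lambda$. Induction on $N$ gives the following.

\begin{corollary}\label{path sum}
We have $f^\lambda=\#\mathcal B_\lambda$ and
\[
D(\lambda)\le\sum_{w\in\mathcal B_\lambda}\sum_{t=1}^N
\log\gamma_{w_t}(\nu^w(t)).
\]
\end{corollary}

\begin{example}
For $n=2$ and $\lambda=(2,2)$ the ballot sequences are $1122$ and $1212$.
They contribute $\log 3$ and $\log 4$. The lattice $S^\lambda$ has Gram
matrix $\left(\begin{smallmatrix}4&2\\2&4\end{smallmatrix}\right)$, of
determinant $12$.
\end{example}

\section{Invariant tensors}\label{invariants}

The group $\SL(n,\C)$ has nonzero invariants in $(\C^n)^{\otimes N}$ only
if $N=nk$ for some integer $k$. In that case the space of invariants is
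$H^{(k,\dots,k)}\otimes\C$. Set
\[
\Lambda_{n,N}=S^{(k,\dots,k)},\qquad
s_n(N)=-\slope(\Lambda_{n,N})
=\frac{\log\covol\Lambda_{n,N}}{\rk\Lambda_{n,N}} .
\]
Thus $\Lambda_{n,N}$ is generated by the $\Sym_N$-orbit of
$\delta_n^{\otimes k}$. Its Gram determinant is a positive integer, so
$s_n(N)\ge0$.

\begin{theorem}\label{small slope}
For fixed $n$ we have $s_n(N)/N\to0$ as $N\to\infty$ through multiples of
$n$.
\end{theorem}

\begin{proof}
We have $s_1(N)=0$, so let $n\ge2$ and $\lambda=(k,\dots,k)$. The hook
length formula gives
\[
f^\lambda=\frac{N!}{(k!)^n}\prod_{j=0}^{n-1}\binom{k+j}{j}^{-1}.
\]
The first factor is the largest of at most $(N+1)^n$ multinomial
coefficients with sum $n^N$, and $\binom{k+j}j\le(N+1)^j$. Hence
\begin{equation}\label{many}
f^\lambda\ge n^N(N+1)^{-n^2}.
\end{equation}

Fix an integer $R\ge1$ and let $N\ge R$. Call a time $t$ \emph{narrow}
for a ballot sequence $w$ if $\nu^w_j(t)-\nu^w_{j+1}(t)<R$ for some
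$j<n$. This depends only on the first $t$ letters of $w$. From the
definition of $\gamma_i$ we get
\begin{equation}\label{step}
\log\gamma_{w_t}(\nu^w(t))\le
\begin{cases} n&\text{for all }t,\\
n/R&\text{if $t$ is not narrow.}\end{cases}
\end{equation}

We show that narrow times are rare. Fix $a$ with $0\le a<R$ and set
$q=1-n^{-R}$. Let $M_a(w)$ be the number of narrow times $t\le N-R$ with
$t\equiv a\pmod R$. We claim that
\begin{equation}\label{moment}
\sum_wq^{-M_a(w)}\le n^N,
\end{equation}
where $w$ runs over all ballot sequences of length $N$. For
$t\equiv a\pmod R$ let $Y_t$ be the weighted number of ballot sequences
of length $t$, where a sequence has a factor $q^{-1}$ for each narrow
time $t'<t$ with $t'\equiv a\pmod R$. Then $Y_a\le n^a$. A ballot
sequence of length $t$ has at most $n^R$ extensions to a ballot sequence
of length $t+R$. If $t$ is narrow and $j$ is as in the definition, then
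the extension by $R$ letters $j+1$ is not allowed, so there are at most
$qn^R$ extensions. Hence $Y_{t+R}\le n^RY_t$, and $Y_t\le n^t$. Take the
largest $t\le N$ with $t\equiv a\pmod R$. There are at most $n^{N-t}$
choices for the remaining letters, and \eqref{moment} follows.

Let $\overline M_a$ be the mean of $M_a$ on $\mathcal B_\lambda$. By
Jensen's inequality, \eqref{moment} and \eqref{many},
\[
q^{-\overline M_a}\le n^N/f^\lambda\le(N+1)^{n^2}.
\]
Since $-\log q\ge n^{-R}$, we obtain
$\overline M_a\le n^{R+2}\log(N+1)$. A sequence $w$ has at most
$R+\sum_aM_a(w)$ narrow times. Now Corollary~\ref{path sum} and
\eqref{step} give
\[
2s_n(N)=\frac{D(\lambda)}{f^\lambda}\le
\frac{nN}R+nR\bigl(1+n^{R+2}\log(N+1)\bigr).
\]
Thus $\limsup s_n(N)/N\le n/(2R)$, and $R$ is arbitrary.
\end{proof}

\begin{remark}
The generators of $\Lambda_{n,N}$ have length $(n!)^{N/(2n)}$, so
Hadamard's inequality gives only $s_n(N)/N\le(\log n!)/(2n)$. This has
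the order of magnitude of the error terms quoted in the introduction.
\end{remark}

The invariant tensors of an arbitrary Hermitian bundle depend only on its
determinant.

\begin{lemma}\label{embedding}
Let $E$ be a Hermitian bundle of rank $n$ and let $N=nk$. There is an
$\OO$-linear map
\[
\iota_E\colon\Lambda_{n,N}\otimes_\Z(\det E)^{\otimes k}\to E^{\otimes N}
\]
which at every $\sigma$ is an isometry onto the space of
$\SL(E_\sigma)$-invariants in $E_\sigma^{\otimes N}$.
\end{lemma}

\begin{proof}
Let $b_1,\dots,b_n$ be a basis of $E\otimes\K$, viewed as an isomorphism
$b\colon\K^n\to E\otimes\K$. Define a $\K$-linear map by
\[
\iota_E\bigl(s\otimes(b_1\wedge\dots\wedge b_n)^{\otimes k}\bigr)
=b^{\otimes N}(s),\qquad s\in\Lambda_{n,N}.
\]
For every $n\times n$ matrix $g$ we have $g^{\otimes N}s=(\det g)^ks$.
Hence the same formula holds for every basis, also after an extension of
scalars. Using bases of the localizations of $E$ at the primes of $\OO$,
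we see that $\iota_E$ is defined over $\OO$. Using an orthonormal basis
of $E_\sigma$, we get the assertion at $\sigma$.
\end{proof}

\section{Geometrically semistable submodules}

Let $E_1,\dots,E_d$ be Hermitian bundles of positive ranks
$n_1,\dots,n_d$, let $a_1,\dots,a_d$ be positive integers and set
$W=\bigotimes_iE_i^{\otimes a_i}$.

\begin{definition}\label{geom ss}
A submodule $V\subset W$ of rank $r\ge1$ is \emph{geometrically
semistable} if, for some $\sigma$, there is a homogeneous polynomial $P$
of positive degree on $\bigwedge^rW_\sigma$ which is invariant under
$\prod_i\SL(E_{i,\sigma})$ and does not vanish identically on the line
$\det V_\sigma$.
\end{definition}

This condition does not involve the norms.

\begin{theorem}\label{height}
If $V\subset W$ is geometrically semistable, then
$\slope(V)\le\sum_ia_i\slope(E_i)$.
\end{theorem}

\begin{proof}
Let $\sigma$ and $P$ be as in the definition. Let $k$ be the degree of
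$P$, set $N=rk$ and choose $0\ne z\in\det V_\sigma$. The
antisymmetrization map
$\alpha\colon\bigwedge^rW_\sigma\to W_\sigma^{\otimes r}$ has an
equivariant left inverse. Polarizing $P$ and composing with the $k$th
tensor power of this left inverse, we get an invariant linear form $\ell$
on
\[
W_\sigma^{\otimes N}=\bigotimes_iE_{i,\sigma}^{\otimes a_iN}
\]
such that $\ell(\alpha(z)^{\otimes k})=P(z)\ne0$. The space of invariant
linear forms is the tensor product of the spaces of
$\SL(E_{i,\sigma})$-invariants in $(E_{i,\sigma}^\vee)^{\otimes a_iN}$.
Since it is nonzero, each $k_i:=a_iN/n_i$ is an integer. Set
\[
A=\Lambda_{r,N}\otimes_\Z(\det V)^{\otimes k},\qquad
B=\Bigl(\bigotimes_i\Lambda_{n_i,a_iN}\Bigr)^{\vee}\otimes_\Z
\bigotimes_i(\det E_i)^{\otimes k_i}.
\]
The group $\Sym_N$ acts irreducibly on $\Lambda_{r,N}\otimes\C$, and
$\prod_i\Sym_{a_iN}$ acts irreducibly on the complexification of
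$\bigotimes_i\Lambda_{n_i,a_iN}$ and on its dual. By
Lemma~\ref{irreducible}, $A$ and $B$ are semistable. By (S1),
\[
\slope(A)=N\slope(V)-s_r(N),\qquad
\slope(B)=N\sum_ia_i\slope(E_i)+\sum_is_{n_i}(a_iN).
\]

Let $\psi\colon W^{\otimes N}\to B$ be the transpose of
$\bigotimes_i\iota_{E_i^\vee}$, and let $\varphi$ be the composition
\[
A\xrightarrow{\ \iota_V\ }V^{\otimes N}\subset W^{\otimes N}
\xrightarrow{\ \psi\ }B .
\]
By Lemma~\ref{embedding}, $\varphi$ has norm at most $1$. By the same
lemma, $\ell$ factors through $\psi_\sigma$, and the
$\SL(V_\sigma)$-invariant tensor $\alpha(z)^{\otimes k}$ lies in the
image of $A_\sigma$. Since $\ell(\alpha(z)^{\otimes k})\ne0$, we have
$\varphi\ne0$. Lemma~\ref{slope inequality} gives
$\slope(A)\le\slope(B)$, that is,
\[
\slope(V)\le\sum_ia_i\slope(E_i)
+\frac1N\Bigl(s_r(N)+\sum_is_{n_i}(a_iN)\Bigr).
\]
We may replace $P$ by $P^j$, and hence $N$ by $jN$, for any $j\ge1$. By
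Theorem~\ref{small slope} the last term tends to $0$ as $j\to\infty$.
\end{proof}

\begin{remark}
Equality holds for $V=W$.
\end{remark}

\section{Deformation of the norms}\label{deformation}

Let $E$ and $F$ be Hermitian bundles of positive ranks $n$ and $m$. Fix
an embedding $\sigma$. Let $\D=\R$ if $\sigma$ is real and $\D=\C$
otherwise. Orthonormal bases identify $E\otimes_\sigma\D$ with $\D^n$ and
$F\otimes_\sigma\D$ with $\D^m$. We are then in the situation of
\S\ref{gradient}, with $G=\SL(n,\D)\times\SL(m,\D)$ and $a_1=a_2=1$.

Let $\xi=(\xi_1,\xi_2)\in\liep$ and $t\in\R$. Let $E^t$ be the module $E$
with the norm $x\mapsto\|\exp(t\xi_1)x\|_\sigma$ at $\sigma$, the
conjugate norm at $\bar\sigma$ and the original norms at all other
embeddings. Define $F^t$ in the same way using $\xi_2$. Since $\xi_1$ and
$\xi_2$ have trace zero,
\[
\slope(E^t)=\slope(E),\qquad\slope(F^t)=\slope(F).
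\]
Let $V\subset E\otimes F$ be a submodule of rank $r\ge1$, and let
$z\in Z_\D$ be a nonzero vector in $\det V\otimes_\sigma\D$. If $V^t$
denotes $V$ with the norms of $E^t\otimes F^t$, then
\begin{equation}\label{variation}
\slope(V^t)=\slope(V)-\frac{[\D:\R]}{r[\K:\Q]}
\log\frac{\|\exp(t\xi)\cdot z\|}{\|z\|}.
\end{equation}

\begin{lemma}\label{open closed}
The set of $t$ for which $E^t$ is semistable is closed, and the set of
$t$ for which $E^t$ is stable is open.
\end{lemma}

\begin{proof}
The slope in $E^t$ of a fixed subbundle is a Lipschitz function of $t$,
with constant at most the operator norm $\|\xi_1\|$. This gives the first
assertion. Suppose that $E^s$ is stable. By (S3) only finitely many
proper subbundles of $E^s$ have slope at least $\slope(E)-1$, and their
slopes remain below $\slope(E)$ for $t$ near $s$. The slopes of all other
proper subbundles remain below $\slope(E)$ as long as
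$\|\xi_1\|\,|t-s|<1$.
\end{proof}

\begin{lemma}\label{crude}
There is a constant $C$ such that $\smax(E^t\otimes F^t)\le C$ for all
$t$ for which $E^t$ and $F^t$ are semistable.
\end{lemma}

\begin{proof}
Regard $(E^t)^\vee$ as a Euclidean lattice over $\Z$ with the norm
$(\sum_\tau\|x\|_\tau^2)^{1/2}$, where $\tau$ runs over the embeddings of
$\K$. Its covolume does not depend on $t$, because $\exp(t\xi_1)$ has
determinant $1$. If $E^t$ is semistable, then so is its dual. Hence for
$0\ne x\in(E^t)^\vee$ we have $\adeg(\OO x)\le-\slope(E)$, and therefore
$\max_\tau\|x\|_\tau\ge e^{\slope(E)}$. So the first minimum of the
lattice is bounded below. By Minkowski's second theorem all its
successive minima are bounded above, independently of $t$. Consequently
$(E^t)^\vee$ contains $n$ vectors of bounded norm which are linearly
independent over $\K$. They define an injective map $E^t\to\OO^n$ of
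bounded norm. The same applies to $F^t$, so we get an injective map
$E^t\otimes F^t\to\OO^{nm}$ of bounded norm. Now use (S2).
\end{proof}

\begin{proposition}\label{boundary}
Let $E$ and $F$ be stable, and let $V\subset E\otimes F$ be a nonzero
submodule which is not geometrically semistable. Then there are
$\xi\in\liep$ and $t_0>0$ such that
\begin{enumerate}
\item $E^{t_0}$ and $F^{t_0}$ are semistable and at least one of them is
not stable, and
\item $\slope(V)<\slope(V^{t_0})$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{alternative}(1) we have $0\in\overline{G\cdot z}$.
Choose $\xi$ as in Proposition~\ref{alternative}(2). By
\eqref{variation}, $\slope(V^t)$ is strictly increasing in $t$ and tends
to $+\infty$. Let $J$ be the set of $t\ge0$ for which both $E^t$ and
$F^t$ are stable. It contains $0$, it is open in $[0,\infty)$ by
Lemma~\ref{open closed}, and it is bounded by Lemma~\ref{crude}. Let
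$t_0$ be the smallest element of $[0,\infty)\setminus J$. Then $t_0>0$
and $[0,t_0)\subset J$, so $E^{t_0}$ and $F^{t_0}$ are semistable by
Lemma~\ref{open closed}.
\end{proof}

\section{Tensor products}

\begin{theorem}\label{main}
If $E$ and $F$ are semistable Hermitian bundles over $\OO$, then
$E\otimes F$ is semistable.
\end{theorem}

\begin{proof}
We use induction on $\rk E+\rk F$. If both ranks are $1$ there is nothing
to prove.

Suppose first that one of the bundles, say $E$, is not stable. Then it
has a subbundle $0\ne E'\ne E$ of slope $\slope(E)$. By (S1), $E'$ and
$E/E'$ are semistable of slope $\slope(E)$. By induction, $E'\otimes F$
and $(E/E')\otimes F=(E\otimes F)/(E'\otimes F)$ are semistable of slope
$\slope(E)+\slope(F)$. Lemma~\ref{extension} shows that $E\otimes F$ is
semistable.

Now suppose that $E$ and $F$ are stable, and let $V\subset E\otimes F$ be
a nonzero submodule. If $V$ is geometrically semistable, then
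$\slope(V)\le\slope(E)+\slope(F)$ by Theorem~\ref{height}. If it is not,
choose $\xi$ and $t_0$ as in Proposition~\ref{boundary}. The preceding
paragraph applies to the pair $E^{t_0}$, $F^{t_0}$, which has the same
ranks as $E$, $F$. Thus $E^{t_0}\otimes F^{t_0}$ is semistable, and
\[
\slope(V)<\slope(V^{t_0})\le\slope(E^{t_0})+\slope(F^{t_0})
=\slope(E)+\slope(F).\qedhere
\]
\end{proof}

For $a\in\R$ let $E_{\ge a}$ be the largest term of the
Harder--Narasimhan filtration of $E$ whose successive quotients all have
slope at least $a$. Let $\operatorname{gr}_aE$ be the successive quotient
of slope $a$, or $0$ if there is none.

\begin{corollary}\label{HN}
For all nonzero Hermitian bundles $E$ and $F$ and all $c\in\R$ we have
\[
(E\otimes F)_{\ge c}=\sum_{a+b\ge c}E_{\ge a}\otimes F_{\ge b}.
\]
In particular, $\smax(E\otimes F)=\smax(E)+\smax(F)$.
\end{corollary}

\begin{proof}
The filtrations of $E$ and $F$ split as filtrations of $\OO$-modules.
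Hence the right-hand sides form a filtration by subbundles, and its
graded piece of index $c$ is canonically isomorphic to
$\bigoplus_{a+b=c}\operatorname{gr}_aE\otimes\operatorname{gr}_bF$.
Splitting the filtrations orthogonally at each $\sigma$, we see that this
isomorphism is an isometry, the sum being orthogonal. By
Theorem~\ref{main} and Lemma~\ref{extension}, the graded piece is zero or
semistable of slope $c$. Now apply the uniqueness in (S4).
\end{proof}

The case $\K=\Q$ and $\smax(E),\smax(F)\le0$ reads as follows.

\begin{corollary}\label{lattices}
Let $E$ and $F$ be Euclidean lattices in which every sublattice, of any
rank, has covolume at least $1$ in its real span. Then $E\otimes F$ has
the same property.
\end{corollary}

\section{Integral tensors}

Let $d\ge2$ and let $G=\prod_i\SL(n_i,\R)$ act on
$\R^{n_1}\otimes\dots\otimes\R^{n_d}$. The minimum of the norm on an
orbit closure is attained on the zero fiber of the gradient map. For an
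integral tensor this minimum is either zero or large.

\begin{theorem}\label{capacity}
Let $T\in\Z^{n_1}\otimes\dots\otimes\Z^{n_d}$ and suppose that
$0\notin\overline{G\cdot T}$. Then $\|g\cdot T\|^2\ge\max_in_i$ for all
$g\in G$.
\end{theorem}

\begin{proof}
By symmetry it is enough to prove the lower bound $r:=n_1$. Write
$T=\sum_{j=1}^re_j\otimes T_j$, and set $z=T_1\wedge\dots\wedge T_r$ and
$G'=\prod_{i\ge2}\SL(n_i,\R)$. Let $g'=(g_2,\dots,g_d)\in G'$ and let
$\Gamma$ be the Gram matrix of the vectors $g'\cdot T_j$. By the
inequality of arithmetic and geometric means,
\begin{equation}\label{amgm}
\inf_{g_1\in\SL(r,\R)}\|(g_1,g')\cdot T\|^2
=\inf_{g_1}\operatorname{tr}(g_1\Gamma g_1^{\top})
=r(\det\Gamma)^{1/r}=r\|g'\cdot z\|^{2/r}.
\end{equation}
It follows that $0\notin\overline{G'\cdot z}$. In particular $z\ne0$, and
the $T_j$ generate a module $V$ of rank $r$. For $i\ge2$ let $E_i$ be
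$\Z^{n_i}$ with the norm $x\mapsto\|g_ix\|$. Then $\slope(E_i)=0$. By
Proposition~\ref{alternative}(1),
$V\subset E_2\otimes\dots\otimes E_d$ is geometrically semistable. Its
covolume is $\|g'\cdot z\|$, so Theorem~\ref{height} gives
$\|g'\cdot z\|\ge1$. Now apply \eqref{amgm}.
\end{proof}

\begin{example}
Let $n_1=\dots=n_d=n$ and $T=\sum_{j=1}^ne_j\otimes\dots\otimes e_j$. For
$\xi=(\xi_1,\dots,\xi_d)\in\lieu$ we have
$\langle\xi\cdot T,T\rangle=\sum_i\operatorname{tr}\xi_i=0$. Thus
$\mu(T)=0$, and $0\notin\overline{G\cdot T}$ by (G1). Since $\|T\|^2=n$,
the bound of Theorem~\ref{capacity} is attained.
\end{example}

\end{document}
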